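# Residue duality and a proof of Furter's Rigidity Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Furter's Rigidity Conjecture on compositions of polynomials in all degrees. We prove a stronger statement, which allows any number of factors and includes transversality. The Polydegree Conjecture for plane polynomial automorphisms and the Polydegree Ideal Conjecture follow. The same method proves Sturmfels' conjecture on constant terms of powers for Laurent polynomials with a pole of order two.

## 1. Introduction

### The problem and earlier results

For $m\ge0$ put
$$\mathcal P_m=\{z+\alpha_1z^2+\dots+\alpha_mz^{m+1}\}\cong\mathbb C^m .$$

**Rigidity Conjecture $R(m,n)$** (Furter [F]). *If $a\in\mathcal P_m$, $b\in\mathcal P_n$ and $a\circ b=z+O(z^{m+n+2})$, then $a=b=z$.*

Taken for all $n$, this says that if $a\in\mathcal P_m$ and $a\ne z$, then the inverse series $a^{-1}$ never has $m$ consecutive zero coefficients.

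The conjecture comes from the group $\mathcal G$ of polynomial automorphisms of $\mathbb C^2$. This group is the amalgamated product of the affine group $\mathrm{Aff}$ and the triangular group. The *polydegree* of an automorphism is the sequence of degrees of the triangular factors in a reduced word. Let $\mathcal G_{(d_1,\dots,d_k)}$ be the set of automorphisms of a given polydegree [FM]. The *Polydegree Conjecture* predicts the Zariski closure of $\mathcal G_{(d,e)}$, as in Theorem B below.

To my knowledge, the best previous results are the following.

- Furter [F] proved $R(m,n)$ for $\min(m,n)\le2$. He also showed that $R(m,n)$ implies the Polydegree Conjecture for $(m+1,n+1)$.
- Edo [E] proved $\mathcal G_{(m+n+1)}\subset\overline{\mathcal G_{(m+1,n+1)}}$ when one of $m,n$ divides the other.
- Edo and van den Essen [EE] identified rigidity with a special case of their Strong Factorial Conjecture.
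- Lewis, Perry and Straub [LPS] stated the Polydegree Ideal Conjecture, which adds a determinant condition to rigidity. Their Gröbner basis computations cover $(m,n)=(3,\le48)$, $(4,\le18)$ and $(5,\le11)$.

### New results

Fix $m_1,\dots,m_r\ge0$ with sum $M\ge1$. For $\mathbf a=(a_1,\dots,a_r)\in\prod_i\mathcal P_{m_i}=\mathbb C^M$ write
$$a_r\circ\dots\circ a_1=z+\sum_{j\ge1}c_j(\mathbf a)z^{j+1}.$$
The origin $\mathbf a=0$ is the tuple $(z,\dots,z)$.

**Theorem A.**

1. *If $\mathbf a\neq0$ and $c_1(\mathbf a)=\dots=c_\ell(\mathbf a)=0$, then $dc_1,\dots,dc_\ell$ are linearly independent at $\mathbf a$.*
2. *The only common zero of $c_1,\dots,c_M$ is $\mathbf a=0$. In particular, $R(m,n)$ holds for all $m,n$.*
3. *The map $(c_1,\dots,c_M)\colon\mathbb C^M\to\mathbb C^M$ is finite and surjective, of degree $M!/(m_1!\cdots m_r!)$. It is unramified over $(0,\dots,0,\gamma)$ for every $\gamma\ne0$.*

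**Theorem B** (Polydegree Conjecture). *For all $d,e\ge2$,*
$$\overline{\mathcal G_{(d,e)}}=\mathrm{Aff}\ \cup\bigcup_{2\le k\le d+e-1}\mathcal G_{(k)}\ \cup\bigcup_{\substack{2\le d'\le d\\2\le e'\le e}}\mathcal G_{(d',e')}.$$

Section 4 deduces the Polydegree Ideal Conjecture and the special case of the Strong Factorial Conjecture mentioned above.

The method also applies to constant terms. For $m,n\ge1$ let
$$f=z^{-m}+x_{-m+1}z^{-m+1}+\dots+x_{n-1}z^{n-1}+z^n,$$
and let $C_j$ be the constant term of $f^j$. Duistermaat and van der Kallen [DK] proved that some $C_j$ is nonzero. Sturmfels' conjecture ([S, §2.5], [ESV, Conjecture 1]) says that one can take $j\le m+n$. The case $\min(m,n)=1$ is elementary. For other pairs I know only of computational evidence.

**Theorem C.** *Sturmfels' conjecture holds for $m=2$ and every $n$, and so by symmetry for $n=2$ and every $m$. For $m=2$, the ideal $(C_1,\dots,C_{n+1})$ is radical and has exactly $2^{n+1}-n-2$ zeros.*

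We do not settle Sturmfels' conjecture for $\min(m,n)\ge3$.

### Method and credit

We study a substitution through its adjoint for the residue pairing, as Gorchinskiy and Osipov [GO, Proposition 6.3, Theorem 6.8] do for iterated Laurent series. For an invertible change of parameter, the adjoint is the inverse substitution.

We apply this to a rational map $F$ that is invertible at $0$ but has degree at least two. The adjoint then has two descriptions: substitution of the local inverse, and the trace over all inverse branches. A linear relation among the $dc_j$ gives a quadratic differential, and comparing the two descriptions shows that the trace fixes it.

An area estimate shows that such a differential is zero. This estimate is Thurston's contraction principle [DH], in the form for higher-order poles due to Epstein [Ep]. We prove the case we need.

## 2. The adjoint of a substitution

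Let $F\colon\mathbb P^1\to\mathbb P^1$ be a nonconstant rational map. The *trace* of a rational 1-form or quadratic differential $\eta$ is
$$F_*\eta=\sum_\psi\psi^*\eta,$$
where $\psi$ runs over the local inverse branches of $F$. The trace is rational, and $(F\circ G)_*=F_*G_*$. For 1-forms $\omega,\eta$ we have the projection formula
$$F_*(\omega\cdot F^*\eta)=(F_*\omega)\cdot\eta .$$

In local coordinates where $F$ is $w=z^e$, the trace of $z^j(dz/z)^k$ is $e^{1-k}w^{j/e}(dw/w)^k$ if $e\mid j$, and zero otherwise. Taking $j\ge1$ gives the following fact.

**(T)** A point where a 1-form is holomorphic makes a holomorphic contribution to its trace. A point where a quadratic differential has at most a simple pole contributes at most a simple pole to its trace.

Put
$$\mathcal Q=z^{-3}\,\mathbb C[z^{-1}]\,dz^2 .$$
This is the space of rational quadratic differentials that are holomorphic on $\mathbb C^*$ and have at most a simple pole at $\infty$. Every nonzero element of $\mathcal Q$ has a pole of order at least three at $0$.

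For meromorphic germs of quadratic differentials at $0$, write $q\equiv\tilde q$ if $q-\tilde q$ has at most a simple pole. We pair $q=q(z)dz^2$ with holomorphic germs of vector fields $v=v(z)\partial_z$ that vanish at $0$:
$$\langle q,v\rangle=\operatorname{Res}_0\,q(z)v(z)\,dz .$$
The pairing depends only on the class of $q$ modulo $\equiv$.

**Lemma 1.** *Let $F$ be rational with $F(0)=0$ and $F'(0)\ne0$, and let $\varphi$ be its local inverse at $0$. For $q\in\mathcal Q$ and $v$ as above,*
$$F_*q\equiv\varphi^*q,\qquad\langle q,F^*v\rangle=\langle F_*q,v\rangle,$$
*where $F^*v=\dfrac{v(F(z))}{F'(z)}\,\partial_z$.*

*Proof.* The preimage $0$ of $0$ contributes $\varphi^*q$ to the trace. By (T), every other preimage contributes at most a simple pole. This proves the first formula. Invariance of the residue under a change of parameter gives $\langle q,F^*v\rangle=\langle\varphi^*q,v\rangle$, and the second formula follows. ∎

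**Lemma 2.** *Let $F$ be a rational map of degree at least two with $F(0)=0$. Suppose that, in a local coordinate $\tau$ centred at $0$,*
$$\tau\circ F=\epsilon\tau+O(\tau^k),\qquad\epsilon=\pm1,\quad k\ge2 .$$
*Let $q\in\mathcal Q$ satisfy the following conditions:*

- *(a) $q$ has a pole of order at most $k$ at $0$;*
- *(b) $q$ is invariant modulo $\equiv$ under $\tau\mapsto\epsilon\tau$;*
- *(c) $F_*q\in\mathcal Q$.*

*Then $q=0$.*

*Proof.* **Step 1: the trace fixes $q$.** The local inverse satisfies $\tau\circ\varphi=\epsilon\tau\,(1+O(\tau^{k-1}))$. So for $j\le k$,
$$\varphi^*(\tau^{-j}d\tau^2)=\epsilon^j\tau^{-j}\big(1+O(\tau^{k-1})\big)\,d\tau^2\equiv\epsilon^j\tau^{-j}d\tau^2 .$$
By (a) and (b), $\varphi^*q\equiv q$. By Lemma 1 and (c), $F_*q-q$ is an element of $\mathcal Q$ with at most a simple pole at $0$. Hence $F_*q=q$.

**Step 2: there is no cancellation in the trace.** Let $|q|$ be the area form $|q(z)|\,dx\,dy$. It has finite mass outside any neighbourhood of $0$. By Step 1 and the triangle inequality,
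$$\nu:=\sum_\psi|\psi^*q|-|q|\ \ge0 .$$
Let $D_\delta=\{|\tau|<\delta\}$ with $\delta$ small. The set $F^{-1}(\mathbb P^1\setminus D_\delta)$ is disjoint from $\varphi(D_\delta)$. Change of variables therefore gives
$$\int_{\mathbb P^1\setminus D_\delta}\nu\ \le\int_{\mathbb P^1\setminus\varphi(D_\delta)}|q|-\int_{\mathbb P^1\setminus D_\delta}|q|\ \le\int_{D_\delta\setminus\varphi(D_\delta)}|q| .$$

For some constant $C$, the set $\varphi(D_\delta)$ contains $D_{\delta-C\delta^k}$. The last region thus lies in an annulus of area $O(\delta^{k+1})$, on which $|q|$ has density $O(\delta^{-k})$ by (a). So the last integral is $O(\delta)$. Letting $\delta\to0$ gives $\nu=0$ almost everywhere, and hence outside a finite set by continuity.

**Step 3: conclusion.** Suppose $q\ne0$. Choose a small disc near $0$ that contains no critical value of $F$ and no zero or pole of $q$. On this disc,
$$q=\sum_\psi\psi^*q\qquad\text{and}\qquad|q|=\sum_\psi|\psi^*q| .$$
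Equality in the triangle inequality forces $\varphi^*q/q$ to be real there. This meromorphic function is therefore constant. The constant is $1$, because $\varphi^*q\equiv q$ and $q$ has a pole of order at least three at $0$.

It follows that $\psi^*q=0$ for every branch $\psi\ne\varphi$. Such a branch exists since $\deg F\ge2$. So $q$ vanishes on an open set, a contradiction. ∎

The next lemma will supply condition (c).

**Lemma 3.** *Let $a\in\mathcal P_m$ and $q\in\mathcal Q$. If $\langle q,(h/a')\partial_z\rangle=0$ for $h=z^2,\dots,z^{m+1}$, then $a_*q\in\mathcal Q$.*

*Proof.* The hypothesis says that the Laurent series of $q(z)/a'(z)$ at $0$ has no terms $z^{-3},\dots,z^{-m-2}$. Thus
$$q(z)/a'(z)=u_-+u_+,\qquad u_-\in z^{-m-3}\mathbb C[z^{-1}],\quad u_+\in z^{-2}\mathbb C[[z]] .$$
Consider the identity $q(z)-a'u_-=a'u_+$. The left side has only exponents $\le-3$, since $\deg a'\le m$. The right side has only exponents $\ge-2$. So both sides vanish, and
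$$q=(u_-\,dz)\cdot a^*(dw),\qquad a_*q=a_*(u_-\,dz)\cdot dw .$$
The form $u_-\,dz$ is holomorphic away from $0$, and $a(0)=0$. By (T), $a_*q$ is holomorphic on $\mathbb C^*$. Applying (T) to $q$ shows that $a_*q$ has at most a simple pole at $\infty$. ∎

## 3. Proof of Theorem A

**Part 1.** Put $F_0=z$, $F_i=a_i\circ\dots\circ a_1$ and $F=F_r$. By hypothesis, $\deg F\ge2$ and $F=z+O(z^{\ell+2})$. Suppose that $\sum_{j=1}^\ell\lambda_j\,dc_j=0$ at $\mathbf a$, and set
$$q=\sum_{j=1}^\ell\lambda_jz^{-j-2}\,dz^2\in\mathcal Q .$$

Let $\dot F=O(z^2)$ be the derivative of the composite along any tangent vector at $\mathbf a$. The relation says that $\operatorname{Res}_0\,q(z)\dot F\,dz=0$. Since $q(z)\dot F=O(z^{-\ell})$ and $1/F'=1+O(z^{\ell+1})$, we also have
$$\langle q,(\dot F/F')\,\partial_z\rangle=0 .$$

Vary only $a_i$, in a direction $h\in\{z^2,\dots,z^{m_i+1}\}$. The chain rule gives
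$$(\dot F/F')\,\partial_z=F_{i-1}^*\big((h/a_i')\,\partial_z\big).$$
Put $q_i=(F_i)_*q$. By Lemma 1,
$$\langle q_{i-1},(h/a_i')\,\partial_z\rangle=0\qquad\text{for all such }h .$$

We have $q_0=q\in\mathcal Q$ and $q_i=(a_i)_*q_{i-1}$. By Lemma 3 and induction, every $q_i$ lies in $\mathcal Q$. In particular, $F_*q\in\mathcal Q$. Lemma 2, with $\tau=z$, $\epsilon=1$ and $k=\ell+2$, gives $q=0$. So all $\lambda_j$ vanish.

**Part 2.** Let $t\in\mathbb C^*$ act by $a_i(z)\mapsto t^{-1}a_i(tz)$. The coefficient $\alpha_{ij}$ of $z^{j+1}$ in $a_i$ has weight $j$, and $c_j$ is homogeneous of weight $j$. The Euler vector field $E=\sum j\,\alpha_{ij}\,\partial/\partial\alpha_{ij}$ vanishes only at the origin and satisfies
$$dc_j(E)=j\,c_j .\tag{1}$$
At a nonzero common zero of $c_1,\dots,c_M$, Part 1 would give $M$ independent linear forms on $\mathbb C^M$. By (1), they would all kill the nonzero vector $E$, which is impossible.

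**Part 3.** By Part 2, $c_1,\dots,c_M$ is a homogeneous system of parameters of the graded ring $\mathbb C[\alpha_{ij}]$. This ring is Cohen–Macaulay, so it is a finite free module over $\mathbb C[c_1,\dots,c_M]$. Comparing Hilbert series, its rank is
$$\lim_{t\to1}\frac{\prod_{j=1}^M(1-t^j)}{\prod_i\prod_{j=1}^{m_i}(1-t^j)}=\frac{M!}{m_1!\cdots m_r!}.$$
At a point over $(0,\dots,0,\gamma)$ with $\gamma\ne0$, the forms $dc_1,\dots,dc_{M-1}$ are independent and kill $E$, while $dc_M(E)=M\gamma\ne0$. So all $M$ forms are independent. ∎

For later use, put $\|\mathbf a\|=\max_{i,j}|\alpha_{ij}|^{1/j}$. Part 2, homogeneity and compactness of $\{\|\mathbf a\|=1\}$ give constants $K,K_j$ such that
$$\|\mathbf a\|\le K\max_{j\le M}|c_j(\mathbf a)|^{1/j},\qquad|c_j(\mathbf a)|\le K_j\|\mathbf a\|^j\quad(j\ge1).\tag{2}$$

**Remark.** Once the composite $F$ is viewed as a dynamical system, Part 2 has a second proof by the classical theorems of Leau and Fatou [M, §10]. By the chain rule, $F$ has at most $M$ finite critical values. If $F\neq z$ and $F=z+O(z^{M+2})$, then the fixed point $0$ has at least $M+1$ disjoint parabolic basins. Each contains a finite critical value, which is a contradiction. This count does not give Part 1, which we need in the next section.

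## 4. Coefficients of inverse series

Let $a=z+x_1z^2+\dots+x_ez^{e+1}$, and write $a^{-1}=z+\sum_{j\ge1}g_j(x)z^{j+1}$.

**Corollary 4.** *Let $d,e\ge1$. The only common zero of $g_d,\dots,g_{d+e-1}$ in $\mathbb C^e$ is $0$. Their Jacobian determinant is nonzero at every nonzero common zero of $g_d,\dots,g_{d+e-2}$.*

*Proof.* We apply Theorem A to pairs $(a,b)\in\mathcal P_e\times\mathcal P_{d-1}$, so $M=d+e-1$. Write $b-a^{-1}=\sum_{j\ge1}y_jz^{j+1}$. Then $y_j=-g_j$ for $j\ge d$, and
$$b\circ a-z=\sum_jy_j\,a(z)^{j+1}.$$
Hence $c_j=y_j+\sum_{i<j}p_{ij}(x)\,y_i$ for some polynomials $p_{ij}$.

Let $x\ne0$ be a common zero of $g_d,\dots,g_{M-1}$, and take $b$ to be the truncation of $a^{-1}$ in degree $d$. Then $y_j=c_j=0$ for $j<M$. By Theorem A(2), $g_M=-c_M\ne0$. This proves the first claim.

By Theorem A(3), $dc_1,\dots,dc_M$ are independent at $(a,b)$. At this point they are related to $dy_1,\dots,dy_M$ by a unitriangular matrix. So $dg_d,\dots,dg_M$ are independent. ∎

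**The Polydegree Ideal Conjecture.** The conjecture $PIC(d,e)$ of [LPS] states that, in $\mathbb Q[x_1,\dots,x_e]$, the radical of $(g_d,\dots,g_{d+e-1})$ is maximal and the radical of $(g_d,\dots,g_{d+e-2})$ does not contain
$$\det\Big([z^{j-i}]\,(a/z)^{-j-3}\Big)_{0\le i\le e-1,\ \ d-1\le j\le d+e-2}.$$
(In [LPS] the entries are written out by the multinomial theorem.)

Lagrange inversion gives $g_{j+1}=\frac1{j+2}[z^{j+1}](a/z)^{-j-2}$. So the $(i,j)$ entry is $-\partial g_{j+1}/\partial x_{i+1}$, and the determinant is, up to sign, the Jacobian in Corollary 4. The $e-1$ polynomials $g_d,\dots,g_{d+e-2}$ vanish at $0\in\mathbb C^e$, so they also have a nonzero common zero. Thus **$PIC(d,e)$ holds for all $d,e$.**

**The Strong Factorial Conjecture.** Let $\mathcal L$ be the linear form with $\mathcal L(X_1^{l_1}\cdots X_m^{l_m})=l_1!\cdots l_m!$. By [EE, §2.4], the Rigidity Conjecture is equivalent to the following statement, which is therefore true. If
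$$f=X_1\cdots X_m(\mu_1X_1+\dots+\mu_mX_m)$$
has $N\ge1$ nonzero terms, then no $N$ consecutive members of the sequence $\mathcal L(f),\mathcal L(f^2),\dots$ all vanish.

## 5. Proof of Theorem B

Theorem B follows from Theorem A(2) and the main theorem of [F]. We give a short direct deduction.

The set $\mathcal G_{(d,e)}$ is constructible in the variety of automorphisms of degree at most $de$ [FM]. Its Zariski closure is therefore its closure in $\mathcal G$ under convergence of coefficients. Both sides of the claimed equality are invariant under composition with affine maps on either side. Put $M=d+e-2$.

**A normal form.** Let $W$ be the set of automorphisms $(X,Y)\mapsto(U,V)$ defined by
$$U=A(X)+\lambda Y,\qquad X=B(U)+\mu V,\tag{3}$$
where $\deg A\le e$, $\deg B\le d$ and $\lambda\mu\ne0$. Such a map factors as
$$(X,Y)\mapsto(X,U)\mapsto(U,X)\mapsto(U,V).$$
So its polydegree is $(\deg B,\deg A)$, with entries $\le1$ deleted. Its Jacobian is $-\lambda/\mu$, and its inverse has degree at most $de$.

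Let $T$ be the triangular group of maps $(\alpha X+\beta,\ \gamma Y+p(X))$. Let $T_0=T\cap\mathrm{Aff}$ and $\sigma(X,Y)=(Y,X)$. The Bruhat and Gram–Schmidt decompositions give
$$\mathrm{Aff}\setminus T_0=T_0\,\sigma\,T_0,\qquad\mathrm{Aff}=\mathrm U(2)\,T_0=T_0\,\mathrm U(2).$$
So every element of $\mathcal G_{(d',e')}$ has the form $k_1t_1\sigma t_2k_2$, with $k_1,k_2$ unitary and $t_1,t_2\in T$ of degrees $d',e'$. If $d'\le d$ and $e'\le e$, then $t_1\sigma t_2\in W$.

**The inclusion $\supset$.** Perturbing the coefficients of $A$ and $B$ shows that $W\subset\overline{\mathcal G_{(d,e)}}$. This accounts for the sets $\mathcal G_{(d',e')}$. It remains to approximate
$$(X,\ Y+H(X)),\qquad H=\sum_{j=1}^Mh_jX^{j+1},$$
for arbitrary $h_j$.

For $0<t\le1$, Theorem A(3) provides $(a,b)\in\mathcal P_{e-1}\times\mathcal P_{d-1}$ with $c_j(a,b)=t^{M-j}h_j$ for $j\le M$. By (2), these pairs stay bounded as $t\to0$. Define an element of $W$ by
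$$U=t^{-1}a(tX)+t^MY,\qquad V=t^{-M-1}\big(b(tU)-tX\big).$$
Coefficientwise,
$$\begin{aligned}b(tU)&=b(a(tX))+t^{M+1}Y+O(t^{M+2})\\&=tX+t^{M+1}\big(H(X)+Y\big)+O(t^{M+2}).\end{aligned}$$
Hence $(U,V)\to(X,Y+H(X))$ as $t\to0$.

**The inclusion $\subset$.** Since $\mathrm U(2)$ is compact, it suffices to consider an automorphism $(U_0,V_0)$ that is the limit of a sequence in $W$. We omit the index of the sequence.

The inverses converge too, because their degrees are bounded and their Taylor coefficients depend continuously on the map. By (3), the data $A,B,\lambda,\mu$ converge. The Jacobian $-\lambda/\mu$ has a nonzero limit. So either $(U_0,V_0)\in W$ and we are done, or $\lambda,\mu\to0$.

In the second case the limits satisfy $B_0(A_0(X))=X$, so $A_0$ has degree one. Replace $U$ by $(U-A(0))/A'(0)$, and then replace $V$ by $V-V(0,0)-V_X(0,0)\,U$. These affine changes preserve $W$ and converge to invertible affine maps.

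Now $A\in\mathcal P_{e-1}$ and $V(X,0)=O(X^2)$. The identity
$$B(A(X))=X-\mu V(X,0)$$
shows that $B\in\mathcal P_{d-1}$. It also shows that the coefficient of $X^{j+1}$ in $V(X,0)$ is $-c_j(A,B)/\mu$.

These coefficients converge, so $c_j(A,B)=O(|\mu|)$. By (2),
$$\|(A,B)\|=O(|\mu|^{1/M}),\qquad c_j(A,B)=O(|\mu|^{j/M})=o(|\mu|)\quad\text{for }j>M .$$
Therefore $U_0=X$ and $\deg V_0(X,0)\le M+1$. The Jacobian is a nonzero constant $J$, so $V_0=JY+V_0(X,0)$. The limit is thus triangular of degree at most $M+1=d+e-1$. ∎

## 6. Proof of Theorem C

Let the top coefficient vary too. Thus
$$f=z^{-2}+x_{-1}z^{-1}+\dots+x_nz^n$$
ranges over an affine space of dimension $n+2$.

**Proposition 5.** *If $x_n\ne0$ and $C_1=\dots=C_\ell=0$ at $f$, then $dC_1,\dots,dC_\ell$ are linearly independent at $f$.*

*Proof.* **Step 1: an auxiliary rational map.** Choose the local coordinate $\tau=z+O(z^2)$ with $f=\tau^{-2}$, and write
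$$z=\zeta(\tau)=\tau\exp\sum_{j\ge1}\gamma_j\tau^j .$$
By invariance of the residue, $C_j=\operatorname{Res}_0\,\tau^{-2j}\,d\log\zeta=2j\gamma_{2j}$.

The rational map
$$S(z)=-\frac1{zf(z)}$$
has degree $n+2$ and fixes $0$. It satisfies
$$S(\zeta(\tau))=-\frac{\tau^2}{\zeta(\tau)}=\zeta(-\tau)\exp\Big(-\sum_{j\ge1}\frac{C_j}{j}\tau^{2j}\Big)=\zeta(-\tau)\big(1+O(\tau^{2\ell+2})\big).\tag{4}$$
Hence $\tau\circ S=-\tau+O(\tau^{2\ell+3})$.

**Step 2: the differential attached to a relation.** Suppose that $\sum_{j\le\ell}\lambda_j\,dC_j=0$ at $f$, and put $\rho(w)=\sum_jj\lambda_jw^{j-1}$. The relation says that $z^i\rho(f)$ has zero constant term for $-1\le i\le n$. The constant term of $f\rho(f)$ is $\sum_jj\lambda_jC_j=0$, so the same holds for $i=-2$. Therefore
$$\rho(f)=u_-+u_+,\qquad u_-\in z^{-n-1}\mathbb C[z^{-1}],\quad u_+\in z^3\mathbb C[z].$$
Define
$$\omega=u_-f\,\frac{dz}z,\qquad q=\omega\cdot\frac{dS}S=-\frac{u_-\,(zf)'}{z^2}\,dz^2 .$$
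The exponents in $\omega/dz$ are at most $-2$, so $\omega$ is holomorphic on $\mathbb P^1\setminus\{0\}$. The exponents in $q/dz^2$ lie between $-2\ell-2$ and $-3$, so $q\in\mathcal Q$.

**Step 3: Lemma 2 applies.** Take $F=S$, $\epsilon=-1$ and $k=2\ell+3$. Condition (a) was just checked.

The differential $u_+f\,(dz/z)(dS/S)$ has at most a simple pole at $0$. Also $f\rho(f)=O(\tau^{-2\ell})$, and (4) gives $dS/S=d\log\zeta(-\tau)+O(\tau^{2\ell+1})\,d\tau$. Hence
$$q\equiv f\rho(f)\,\frac{dz}z\,\frac{dS}S\equiv\tau^{-2}\rho(\tau^{-2})\;d\log\zeta(\tau)\;d\log\zeta(-\tau).$$
The last expression is invariant under $\tau\mapsto-\tau$, which proves (b).

Finally, $S_*q=(S_*\omega)\,dw/w$, and $S_*\omega$ is holomorphic on $\mathbb P^1\setminus\{0\}$ by (T). This proves (c).

Lemma 2 gives $q=0$, so $u_-=0$. Then $\rho(f)=u_+$ vanishes at $z=0$, where $f$ has a pole. Hence $\rho=0$, and all $\lambda_j$ vanish. ∎

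We now finish the proof of Theorem C. Under the action $f(z)\mapsto t^2f(tz)$, the function $C_j$ has weight $2j$ and $x_n$ has weight $n+2$. At a point as in Proposition 5, the Euler vector of this action is killed by $dC_1,\dots,dC_\ell$ but not by $dx_n$. So $dC_1,\dots,dC_\ell,dx_n$ are independent, and $\ell\le n+1$. This is Sturmfels' conjecture for $m=2$.

Taking $\ell=n+1$ shows that every zero of $(C_1,\dots,C_{n+1})$ on the hyperplane $x_n=1$ is isolated and simple. So the ideal is radical.

By [ESV, Theorem 2], Sturmfels' conjecture implies that the ideal $(C_1,\dots,C_{m+n-1})$ has degree equal to the number of permutations of $m+n-1$ letters with $m-1$ ascents. For $m=2$, their proof uses the conjecture only for poles of order at most two. We have proved it for order two. For order one, if $i\ge0$ is least with $x_i\ne0$, then $C_{i+1}=(i+1)x_i\ne0$. The number of zeros is therefore the number of permutations of $n+1$ letters with one ascent, which is $2^{n+1}-n-2$. ∎
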